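# Weak homotopy invariance of group homology fails for every Chevalley group

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that the homology of a split semisimple group over $\mathbb C$, made discrete, never agrees with its $\mathbb A^1$-invariant replacement. For $GL_n(\mathbb C)$ the comparison map is a rational isomorphism exactly in degrees at most $n+1$. As a by-product, Suslin's injectivity conjecture is false.

## 1. Introduction

Let $F$ be a field and $F[\Delta^p]=F[x_0,\dots,x_p]/(\sum x_i-1)$. For a linear algebraic group $G$, let $X_G$ be the classifying space of the simplicial group $G(F[\Delta^\bullet])$. *Weak homotopy invariance* with coefficients $R$ is the assertion that the inclusion of constants induces isomorphisms

$$\iota\colon H_d(G(F);R)\longrightarrow H_d(X_G;R).$$

It holds for $GL_\infty$ and $SL_\infty$, by homotopy invariance of $K$-theory. The unstable question arose in Morel's approach to the Friedlander–Milnor conjecture [Mo2].

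### Previous results

- Group homology over infinite fields is invariant under adjoining one variable (Knudson [Kn], Wendt [W1]). With more variables this fails in ranks one and two [KM, W2]. Those failures do not decide the weak form.
- Hutchinson and Wendt [HW] disproved weak homotopy invariance for $SL_2$ in degree $3$ over many fields. Their method requires that $F$ not be quadratically closed. Over quadratically closed fields of characteristic zero they prove that $\iota$ is injective in that degree.

Hutchinson and Wendt ask what happens in higher degrees and for groups of higher rank. To my knowledge, no failure was known over any algebraically closed field, or for any simple group of rank at least two.

### New results

The *Kronecker dimension* $\operatorname{kd}F$ is $\operatorname{trdeg}(F/\mathbb F_p)$ in characteristic $p$, and $1+\operatorname{trdeg}(F/\mathbb Q)$ in characteristic zero. For $n\ge1$, we have $\operatorname{kd}F\ge n$ exactly when $F$ contains a rational function field $k(t_1,\dots,t_{n-1})$, where $k=\mathbb Q$ or $k=\mathbb F_p(x)$. We keep this meaning of $k$ throughout.

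**Theorem A.** *Let $G$ be a split semisimple group of rank $\ell\ge1$.*

1. *If $\operatorname{kd}F\ge2$, for example if $F=\mathbb C$, then $\iota$ is not surjective in degree $2\ell+2$ for $R=\mathbb Q$, and hence for $R=\mathbb Z$.*
2. *There is an integer $M\ge1$, depending only on the root datum, with the following property. If $F$ is infinite and finitely generated, and $p\nmid M$ is a prime other than $\operatorname{char}F$, then $\iota$ is not surjective in degree $2\ell+2$ for $R=\mathbb F_p$.*

In case (1) it follows that $G(F)\to G(F[x_1,\dots,x_N])$ is not a rational homology isomorphism for some $N$, whatever the rank of $G$.

**Theorem B.** *Let $n\ge2$ and $R=\mathbb Q$. Let $F$ be infinite and not formally real.*

1. *For $GL_n$, the map $\iota$ is bijective for $d\le n+1$. If $\operatorname{kd}F\ge n$, its kernel is infinite-dimensional for every $d\ge n+2$.*
2. *Let $F$ be algebraically closed. For $SL_n$, the map $\iota$ is bijective for $d\le n+1$, and is not injective for $d=n+2$ if $\operatorname{kd}F\ge n$. It is bijective in all degrees if and only if $\operatorname{kd}F\le1$.*

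Suslin conjectured that $H_d(GL_nF;\mathbb Q)\to H_d(GL_{n+1}F;\mathbb Q)$ is injective for all $d,n$ and all infinite $F$ [Sa, Problem 4.13]. This is known for number fields [BY], for $d\le n$ [Su], and for $d=n+1$. The last case is due to Galatius, Kupers and Randal-Williams [GKRW], after low-degree work of Sah, Elbaz-Vincent and Mirzaii. The classes behind Theorem B show that this range is optimal.

**Theorem C.** *If $n\ge2$ and $\operatorname{kd}F\ge n$, then*

$$H_d(GL_nF;\mathbb Q)\to H_d(GL_{n+1}F;\mathbb Q)$$

*has infinite-dimensional kernel for every $d\ge n+2$. Suslin's conjecture holds for an infinite field $F$ if and only if $\operatorname{kd}F\le1$.*

We prove nothing about finite coefficients over algebraically closed fields, which is the case relevant to the Friedlander–Milnor conjecture.

### Method

The starting point is an idea of Mirzaii [Mir, Theorem A]. In degree $n+1$ he turns relations in Milnor $K$-theory into Pontryagin products of diagonal matrices that die on stabilization. He then multiplies the relations by scalar matrices to show that these classes are torsion.

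We replace the scalars by the centralizer of a root subgroup $SL_2$. In §3 this carries a Steinberg relation from $SL_2$ to every $G$. In §4 it gives cycles to which Mirzaii's torsion argument applies only after one stabilization. The main new tool, in §5, is a characteristic class that detects these cycles before stabilization.

## 2. Quoted results

Homology has rational coefficients unless stated otherwise. Write $X_n=X_{SL_n}$ and $Y_n=X_{GL_n}$ for $n\le\infty$. The spaces $X_n$ are simply connected.

**(Q1) Stability.** Let $F$ be infinite. The map $H_d(GL_nF)\to H_d(GL_\infty F)$ is bijective for $d\le n$ and injective for $d=n+1$. The group $H_{n+1}(GL_\infty F)$ is the direct sum of the image of $H_{n+1}(GL_nF)$ and the Hurewicz image of $K^M_{n+1}(F)\otimes\mathbb Q$. See [Su, Theorem 3.4, Corollary 4.4] and [GKRW].

**(Q2) Global fields.** For a global function field $E$, the group $SL_nE$ is rationally acyclic. This follows from Harder's vanishing theorem for $S$-arithmetic groups [Ha] by letting $S$ grow.

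For a number field $E$, the real cohomology of $SL_nE$ is the continuous cohomology of $SL_n(E\otimes\mathbb R)$. Stabilization is injective on the homology of $SL_nE$ and of $GL_nE$ [BY].

In particular, the reduced cohomology of $SL_2\mathbb Q$ is spanned by the Euler class, which $\operatorname{diag}(-1,1)$ negates. So for both choices of $k$, the Hochschild–Serre spectral sequence gives

$$\det\colon H_*(GL_2k)\xrightarrow{\ \cong\ }H_*(k^\times).\tag{1}$$

**(Q3) Homotopy of $SL_2$.** We form $\mathbb A^1$-homotopy sheaves over the prime field. Then $\pi_{i+1}X_n=\pi_i^{\mathbb A^1}(SL_n)(F)$ [AHW, Theorem 2.4.2, §3.3]. By [Mo1, Theorems 3.37, 6.40, §7.3],

$$\pi_1^{\mathbb A^1}(SL_2)=\mathbf K_2^{MW},\qquad \pi_2^{\mathbb A^1}(SL_2\wedge SL_2)=\mathbf K_4^{MW}.$$

Up to sign, the smash product is the product in Milnor–Witt $K$-theory, where $[s][1-s]=0$. Every morphism of sheaves of groups $\mathbf K_2^{MW}\to\mathbf K_2^M$ is an integer multiple of $[b][c]\mapsto\{b,c\}$.

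**(Q4) Chern classes.** Let $\mathcal E_i$ be the value at $F$ of the motivic Eilenberg–Mac Lane space $K(\mathbb Z(i),2i)$. Thus $\pi_j\mathcal E_i=H^{2i-j}(F,\mathbb Z(i))$. This space is $(i-1)$-connected, with $\pi_i=K_i^M(F)$.

The Chern classes $c_i\colon Y_n\to\mathcal E_i$ commute with stabilization and are null for $i>n$. The composite $K_i^M(F)\to K_i(F)\xrightarrow{c_i}K_i^M(F)$ is multiplication by $\pm(i-1)!$. If $F$ is not formally real, then

$$(c_2,\dots,c_n)\colon X_n\to\mathcal E_2\times\dots\times\mathcal E_n$$

is a rational equivalence [AFH, Theorem 5.2.1, §5.3].

## 3. Proof of Theorem A

Let $R=\mathbb Q$ in case (1) and $R=\mathbb F_p$ in case (2). We construct $u\in H^2(X_G;R)$ such that $u^{\ell+1}$ is nonzero but vanishes on $G(F)$. Since $R$ is a field, this proves that $\iota$ is not surjective.

Choose a faithful representation $\rho\colon G\to SL_N$ defined over $\mathbb Z$, a split maximal torus, and a root $\alpha$. On cocharacters, consider the positive definite form

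$$\beta(\lambda,\mu)=\sum_\omega\langle\omega,\lambda\rangle\langle\omega,\mu\rangle,$$

summed over the weights of $\rho$ with multiplicity. Let $\lambda_1,\dots,\lambda_{\ell-1}$ be a basis of the cocharacters annihilated by $\alpha$, and put

$$M=(\ell+1)!\;\beta(\alpha^\vee,\alpha^\vee)\,\det\big(\beta(\lambda_i,\lambda_j)\big).$$

Then $M$, and in particular $2$, is invertible in $R$.

### The class $u$

We choose a valuation $v$, with ring $\mathcal O$ and maximal ideal $\mathfrak m$, that is discrete or trivial on each finitely generated subfield. We also choose a homomorphism $\chi\colon F^\times/(1+\mathfrak m)\to R$ and elements $t,a$ with

$$v(t)=1,\quad v(a)=0,\quad\chi(t)=0,\quad\chi(a)=1.$$

In case (1), take a transcendence basis $S\cup\{t\}$ of $F/k$ and extend the $t$-adic valuation of $k(S)(t)$ to $v\colon F^\times\to\mathbb Q$. Take $a\in k^\times$ of infinite order. Then $t$ and $a$ are independent in $(F^\times/(1+\mathfrak m))\otimes\mathbb Q$, so $\chi$ exists.

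In case (2), it suffices to find a normalized discrete valuation whose residue field has multiplicative group surjecting onto $\mathbb Z/p$. If $F$ is global, take a finite place not dividing $p$ that splits completely in $F(\mu_p)$. Otherwise normalize the valuation of case (1). Its residue field is infinite and finitely generated, so its multiplicative group has a nonzero free abelian summand.

Define

$$\kappa(b,c)=v(b)\chi(c)-v(c)\chi(b).$$

This is a Steinberg symbol. Indeed, suppose $b+c=1$. Then either both are units, or one of $b$, $c$, $-b/c$ lies in $1+\mathfrak m$. In each case $\kappa(b,c)=0$.

So $\kappa$ is an element of $\operatorname{Hom}(K_2F,R)=H^2(SL_\infty F;R)=H^2(X_\infty;R)$. Put $u=\rho^*\kappa$.

For commuting elements $g,h$, write $g\wedge h$ for their Pontryagin product in $H_2$. The formula for commutators of diagonal matrices [Mil, Lemma 8.3] gives, with a universal sign,

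$$\langle u,\lambda(b)\wedge\mu(c)\rangle=\pm\beta(\lambda,\mu)\,\kappa(b,c).\tag{2}$$

### The class $u^{\ell+1}$ vanishes on $G(F)$

Every homology class comes from a finitely generated subfield containing $t$, so we may assume $v$ is discrete. Then $G(F)$ acts on the Bruhat–Tits building $\mathcal B$ of $G$ over the completion. This is a contractible complex of dimension $\ell$ with bounded cell stabilizers.

Under $\rho$, a bounded subgroup preserves a lattice, so it is conjugate in $GL_NF$ into $SL_N\mathcal O$. Conjugation preserves $\kappa$. Also $\kappa$ vanishes on the image of $K_2(\mathcal O)$, because it factors through the tame symbol. Hence $u$ vanishes on every cell stabilizer.

We now use a standard nilpotence argument, as in [Qu]. In the barycentric subdivision, let $U_i$ be the disjoint union of the open stars of the barycentres of the $i$-cells. The equivariant cohomology of $U_i$ is a product of cohomology groups of cell stabilizers. So $u$ lifts to $H^2_{G(F)}(\mathcal B,U_i;R)$ for each $i$. Since $U_0,\dots,U_\ell$ cover $\mathcal B$, the product of these lifts is zero.

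### The class $u^{\ell+1}$ is nonzero on $X_G$

Put $s=t^{-1}$ and consider

$$x=[a][s],\qquad y=[1-s][a]\qquad\text{in }K_2^{MW}(F)=\pi_2X_2.$$

Their Whitehead product corresponds, up to sign, to their Samelson product in $SL_2(F[\Delta^\bullet])$. The latter is the image of $x\wedge y$ under the commutator map $SL_2\wedge SL_2\to SL_2$. By (Q3),

$$x\wedge y=\pm[a][s][1-s][a]=0.$$

Hence $x\vee y$ extends to a map $S^2\times S^2\to X_2$.

Let $\varphi\colon SL_2\to G$ be the homomorphism attached to $\alpha$. By (Q3), the map $\pi_2X_2\to K_2F$ induced by $\rho\varphi$ is an integer $\nu$ times the canonical one. By (2), $u$ is nonzero on $\alpha^\vee(t)\wedge\alpha^\vee(a)$. This class comes from $H_2(X_2;\mathbb Z)=\pi_2X_2$, so $\nu\ne0$ in $R$. Moreover

$$\langle\varphi^*u,x\rangle=\nu\kappa(a,s)=\nu,\qquad \langle\varphi^*u,y\rangle=\nu\kappa(1-s,a)=-\nu.$$

The elements $\lambda_i(t),\lambda_i(a)$ commute with each other and with $\varphi(SL_2(F[\Delta^\bullet]))$. Multiplying by them gives a map

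$$S^2\times S^2\times(S^1)^{2\ell-2}\longrightarrow X_G.$$

By (2) and the Künneth formula, $u$ pulls back to

$$\nu\sigma_1-\nu\sigma_2\pm\sum_{i,j}\beta(\lambda_i,\lambda_j)\,\eta_i\eta_j',$$

where $\sigma_1,\sigma_2$ are the generators for the spheres and $\eta_i,\eta_j'$ those for the circles. The $(\ell+1)$st power of this class has value

$$\pm(\ell+1)!\,\nu^2\det(\beta(\lambda_i,\lambda_j))\ne0$$

on the fundamental class. This proves Theorem A. ∎

## 4. Cycles that die after one stabilization

Let $T_n\subset GL_nF$ be the diagonal subgroup, so that $H_*(T_n)=\Lambda^*(T_n\otimes\mathbb Q)$. Write $[b]_j\in H_1(T_n)$ for the diagonal matrix with $b$ in position $j$ and $1$ in the other positions.

Let $q\ge3$, $a_1,\dots,a_q\in k^\times$ and $t_1\in F^\times$. Put

$$\zeta=([a_1]_1-[a_1]_2)([a_2]_1-[a_2]_2),\qquad z=[t_1]_1\,\zeta\,[a_3]_1\cdots[a_q]_1\in H_{q+1}(T_2).$$

**Lemma 1.** *The image of $z$ in $H_{q+1}(GL_3F)$ is zero.*

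*Proof.* Put

$$y=\prod_{i=3}^q\big([a_i]_1+[a_i]_2-[a_i]_3\big).$$

By (1), $\zeta$ vanishes in $H_2(GL_2k)$. The classes $[t_1]_1+[t_1]_2$ and $y$ come from the group of matrices $\operatorname{diag}(b,b,c)$, which centralizes the upper left $GL_2$. Therefore

$$([t_1]_1+[t_1]_2)\,\zeta y=0\quad\text{in }H_*(GL_3F).$$

The transposition $(12)$ fixes $\zeta$ and $y$, and acts trivially on $H_*(GL_3F)$. So the two summands are equal, and $[t_1]_1\zeta y=0$ there.

Both $[t_1]_1\zeta y$ and $z$ come from the block subgroup $F^\times\times GL_2k$. They have the same image under $\mathrm{id}\times\det$, which identifies $[a_i]_2$ with $[a_i]_3$. By (1), they are equal in the homology of that subgroup. ∎

For $n\ge2$ and $t_1,\dots,t_{n-1}\in F^\times$, define

$$\xi=z\,[t_2]_3[t_3]_4\cdots[t_{n-1}]_n\in H_{n-1+q}(T_n).\tag{3}$$

Apply Lemma 1 in the coordinates $1,2,n+1$. The remaining factors centralize that copy of $GL_3$, so $\xi$ vanishes in $H_*(GL_{n+1}F)$.

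## 5. An unstable characteristic class

In this section $v$ is a valuation on $F$, of any rank, with nonzero divisible value group $\Gamma$. Fix $n\ge2$ and put $m=n-1$. Choose homomorphisms

$$\phi_1,\dots,\phi_m\colon\Gamma\to\mathbb Q,\qquad\chi_1,\dots,\chi_q\colon F^\times/(1+\mathfrak m)\to\mathbb Q.$$

Let $\phi_{i,j},\chi_{i,j}\in H^1(T_n)$ be $\phi_i\circ v$ and $\chi_i$ applied to the $j$th entry. Let $\Pi_j$ be the set of bijections $\{1,\dots,m\}\to\{1,\dots,n\}\setminus\{j\}$.

**Proposition 2.** *There is a class $\Theta\in H^{m+q}(GL_nF)$ with*

$$\Theta|_{T_n}=\sum_{j=1}^n\Big(\sum_{\pi\in\Pi_j}\prod_{i=1}^m(\phi_{i,\pi(i)}-\phi_{i,j})\Big)\chi_{1,j}\cdots\chi_{q,j}.$$

For $n=2$ this is a version of the Mayer–Vietoris boundary for the Bruhat–Tits tree, which Knudson used to study $SL_2$ of Laurent polynomial rings [Kn]. In general we use norms, following Goldman and Iwahori, arranged in a complex analogous to Rognes' common basis complex.

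### 5.1. An acyclic complex

Let $V=F^n$. For a basis $e$ of $V$, let $A(e)\cong\Gamma^n$ be the set of functions $w\colon V\to\Gamma\cup\{\infty\}$ of the form

$$w\Big(\sum c_ie_i\Big)=\min_i\big(v(c_i)+x_i\big),\qquad x\in\Gamma^n.$$

We call these the *norms split by $e$*. For a set $S$, let $\Delta(S)$ be the simplicial complex of all its finite nonempty subsets. Put $\mathcal X=\bigcup_e\Delta(A(e))$. The group $GL_nF$ acts by $(gw)(y)=w(g^{-1}y)$.

**Lemma 3.** *The complex $\mathcal X$ is acyclic.*

*Proof.* By a *polyhedron* in $\Gamma^n$ we mean the solution set of finitely many weak linear inequalities, with integer coefficients and constants in $\Gamma$. Call a basis *triangular* if it is adapted to the standard flag $V_1\subset\dots\subset V_n$.

**(a) Each $A(e)\cap A(f)$ is a polyhedron in $A(e)$.** Write $f_j=\sum_i g_{ij}e_i$. We claim that the norm $w$ with coordinates $x$ is split by $f$ if and only if

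$$\sum_j\min_i\big(v(g_{ij})+x_i\big)\ \ge\ v(\det g)+\sum_ix_i.\tag{4}$$

Both conditions are unchanged by rescaling basis vectors, so assume $w(e_i)=w(f_j)=0$ for all $i,j$. Then $g$ has entries in $\mathcal O$, and both conditions say that $g\in GL_n\mathcal O$. Finally, (4) is a finite conjunction of weak linear inequalities.

**(b) Finitely many triangular bases split a common norm.** Take $e$ standard, and take $x_i-x_j$ sufficiently large for all $i<j$. For each of the given bases, the $j$th minimum in (4) is then attained at $i=j$, so (4) holds.

**(c) Each $A(e)$ is covered by finitely many $A(f)$ with $f$ triangular.** We use induction on $n$. Let $f_1=\sum c_ie_i$ span $V_1$. Given $w\in A(e)$, choose $i$ minimizing $w(c_ie_i)$. By (4), replacing $e_i$ by $f_1$ gives another basis splitting $w$.

Now apply the induction hypothesis to the hyperplane $H=\langle e_j:j\ne i\rangle$ with its flag $(V_j\cap H)_{j\ge2}$, and adjoin $f_1$ to the resulting bases. There are only finitely many choices of $i$.

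**(d) If a nonempty polyhedron is a finite union of polyhedra, the nerve of this cover is contractible.** For $\Gamma=\mathbb R$ this is the nerve theorem.

In general, fix the integer coefficients of all the inequalities. The assertion that some choice of constants yields a cover with the given nerve is a first-order sentence about ordered groups. The theory of nonzero divisible ordered abelian groups is complete [Ma, §3.1]. So the same nerve occurs over $\mathbb R$.

Now any cycle of $\mathcal X$ lies in a finite union $Z=\bigcup_i\Delta(A(e^i))$. By (c), choose finitely many triangular bases $f$ such that the $A(f)$ cover all the $A(e^i)$. By (b), the complex $W=\bigcup_f\Delta(A(f))$ is a cone.

Let $P$ be a nonempty intersection of some of the $A(e^i)$. Then

$$W\cap\Delta(P)=\bigcup_f\Delta(P\cap A(f)).$$

The nonempty intersections in this union are full simplices. So the union is homotopy equivalent to the nerve of the cover $\{P\cap A(f)\}$ of $P$. By (a) and (d) it is contractible, as is $\Delta(P)$.

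By Mayer–Vietoris, $W\cap Z\to Z$ is therefore a homology isomorphism. Thus every reduced cycle in $Z$ is homologous to one in the cone $W$. ∎

Let $C_p$ be the rational vector space on the tuples $\sigma=(w_0,\dots,w_p)$ of norms split by a common basis, with repetitions allowed. By Lemma 3, $C_*$ is a resolution of $\mathbb Q$ by $GL_nF$-modules.

### 5.2. Types

Let $e$ split $\sigma=(w_0,\dots,w_p)$. The *types* of $\sigma$ are

$$\tau_j=(w_0(e_j),\dots,w_p(e_j))\in\Gamma^{p+1}/\Gamma,\qquad1\le j\le n,$$

where $\Gamma$ is embedded diagonally. A type is *simple* if it occurs for exactly one $j$.

These notions do not depend on $e$. To see this, for $\gamma\in\Gamma^{p+1}$ put

$$V_\gamma=\{y:w_i(y)\ge\gamma_i\text{ for all }i\},\qquad \operatorname{gr}_\gamma=V_\gamma\Big/\sum_{\gamma'>\gamma}V_{\gamma'},$$

using the product order. Each $V_\gamma$ is the direct sum of its intersections with the lines $Fe_j$. Hence

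$$\operatorname{gr}_\gamma=\bigoplus_{j:\ \gamma\in\tau_j}\mathcal Oc_je_j/\mathfrak mc_je_j,\tag{5}$$

where $c_j$ is chosen so that $w_i(c_je_j)=\gamma_i$ for all $i$. So the multiplicity of the type of $\gamma$ is $\dim_{\mathcal O/\mathfrak m}\operatorname{gr}_\gamma$.

For a simple type $\tau$, define

$$L(\sigma,\tau)=\coprod_{\gamma\in\tau}(\operatorname{gr}_\gamma\setminus0).$$

This is a torsor under $F^\times/(1+\mathfrak m)$. If $\tau=\tau_j$, then (5) identifies it with $F^\times e_j/(1+\mathfrak m)$.

The types of a face $d_i\sigma$ are the $d_i\tau_j$. If $d_i\tau_j$ is simple, so is $\tau_j$. In that case (5) shows that the inclusions $V_\gamma\subset V_{d_i\gamma}$ induce a bijection

$$L(\sigma,\tau_j)\to L(d_i\sigma,d_i\tau_j).\tag{6}$$

It is the identity of $F^\times e_j/(1+\mathfrak m)$ in any splitting basis. These bijections are canonical and equivariant, and they satisfy the face identities.

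### 5.3. Proof of Proposition 2

Let $C'_p$ have as basis the pairs $(\sigma,\tau)$ with $\tau$ a simple type of $\sigma$. The differential is $\sum(-1)^i(d_i\sigma,d_i\tau)$, with nonsimple terms set to zero. This is a complex, because faces of nonsimple types are nonsimple. There is an equivariant chain map

$$\operatorname{tr}\colon C_*\to C'_*,\qquad\sigma\mapsto\sum_{\tau\text{ simple}}(\sigma,\tau),$$

because each simple type of a face comes from a unique simple type of $\sigma$.

For an $m$-simplex $\sigma$, write $\delta_i\gamma=\gamma_{i-1}-\gamma_i$ and put

$$\Omega(\sigma,\tau_j)=\sum_{\pi\in\Pi_j}\prod_{i=1}^m\phi_i\big(\delta_i(\tau_{\pi(i)}-\tau_j)\big).$$

This depends only on $\tau_j$ and the multiset of types, so it is well defined and invariant. It has two further properties.

- For fixed $e$ and $j$, it is a sum of cup products of $1$-cocycles on $\Delta(A(e))$. So it satisfies the cocycle identity.
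- It vanishes if $\tau_j$ is not simple. Indeed, every product then has a factor with $\tau_{\pi(i)}=\tau_j$.

Together these show that $\Omega$ is an invariant $m$-cocycle on $C'_*$.

Next let $D_{p,r}$ have as basis the tuples $(\sigma,\tau;y_0,\dots,y_r)$, where $(\sigma,\tau)$ is a basis element of $C'_p$ and $y_i\in L(\sigma,\tau)$. The horizontal differential is that of $C'$, using (6). The vertical differential is the alternating sum of omissions of the $y_i$.

Each torsor is nonempty, so the augmentation $\operatorname{Tot}D\to C'$ is a quasi-isomorphism. Define a cochain supported on $D_{m,q}$ by

$$\theta(\sigma,\tau;y_0,\dots,y_q)=\Omega(\sigma,\tau)\prod_{i=1}^q\chi_i(y_i/y_{i-1}).$$

It is invariant. It kills horizontal boundaries because $\Omega$ is a cocycle and (6) preserves ratios. It kills vertical boundaries because the second factor is a cup product of $1$-cocycles.

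Let $P_*$ be a projective resolution of $\mathbb Q$ over $GL_nF$. By Lemma 3 there is an augmentation-preserving map $P_*\to C_*$, unique up to homotopy. Its composite with $\operatorname{tr}$ lifts through $\operatorname{Tot}D\to C'$, again uniquely up to homotopy. Let $\Theta$ be the class of the pullback of $\theta$.

By this uniqueness, we may compute $\Theta|_{T_n}$ from any projective resolution over $T_n$ and any such lift. Use the tensor square of the homogeneous bar resolution. Let $e$ be the standard basis, and let $w\in A(e)$ satisfy $w(e_j)=0$ for all $j$. A lift is

$$(g_0,\dots,g_p)\otimes(h_0,\dots,h_r)\longmapsto\sum_{j:\ \tau_j\text{ simple}}(\sigma,\tau_j;h_0e_j,\dots,h_re_j),$$

where $\sigma=(g_0w,\dots,g_pw)$.

Here $\delta_i\tau_j$ is the valuation of the $j$th entry of $g_{i-1}^{-1}g_i$. After applying $\theta$ we may sum over all $j$, since $\Omega$ vanishes on nonsimple types. The resulting cocycle represents the stated sum of cup products, up to an overall sign that we absorb into $\Theta$. ∎

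## 6. Proofs of Theorems C and B

### Proof of Theorem C

Let $k(t_1,\dots,t_m)\subset F$, where $m=n-1$. Given $d\ge n+2$, put $q=d-m\ge3$. Choose multiplicatively independent $a_1,\dots,a_q\in k^\times$. The class $\xi$ of (3) dies in $GL_{n+1}F$. We show that it is nonzero in $H_d(GL_n\overline F)$, and hence in $H_d(GL_nF)$.

Take the lexicographic monomial valuation of $k(t_1,\dots,t_m)$, trivial on $k$, and extend it to $\overline F$. The value group is divisible, and the $v(t_i)$ are linearly independent. The elements $t_i,a_j$ are independent in $(\overline F^\times/(1+\mathfrak m))\otimes\mathbb Q$. So we can choose homomorphisms with

$$\phi_i(v(t_j))=\delta_{ij},\qquad\chi_i(a_j)=\delta_{ij},\qquad\chi_i(t_j)=0.$$

We pair $\xi$ with the class $\Theta$ of Proposition 2. Each summand splits into a factor involving the $a_i$ and a factor involving the $t_i$.

The class $\chi_{1,j}\cdots\chi_{q,j}$ has value $\pm1$ on $\zeta[a_3]_1\cdots[a_q]_1$ when $j=1$. Its value is $0$ when $j\ne1$, because of the factor $[a_3]_1$.

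For $j=1$, we evaluate $\prod_i(\phi_{i,\pi(i)}-\phi_{i,1})$ on $[t_1]_1[t_2]_3\cdots[t_m]_n$. The matrix of pairings is diagonal. Its first entry is $-1$. For $i\ge2$, its $i$th entry is $1$ if $\pi(i)=i+1$ and $0$ otherwise. Exactly one $\pi$ contributes, so

$$\langle\Theta,\xi\rangle=\pm1.$$

Now take infinitely many disjoint $q$-tuples from an independent subset of $k^\times$, with dual characters. The resulting classes $\xi$ and $\Theta$ have a diagonal pairing matrix with entries $\pm1$. So the kernel is infinite-dimensional.

The case $n=2$ disproves Suslin's conjecture whenever $\operatorname{kd}F\ge2$. If $\operatorname{kd}F\le1$, then $F$ is a directed union of finite or global fields. For number fields the conjecture holds by (Q2). For finite fields and global function fields, $SL_n$ is rationally acyclic, so $\det$ is a homology isomorphism for every $n\ge1$. ∎

For example, the Pontryagin product of

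$$\operatorname{diag}(t,1),\quad\operatorname{diag}(2,\tfrac12),\quad\operatorname{diag}(3,\tfrac13),\quad\operatorname{diag}(5,1)$$

is nonzero in $H_4(GL_2\mathbb C)$ and zero in $H_4(GL_3\mathbb C)$, for any transcendental $t$.

### Proof of Theorem B

**(1)** Since $F[\Delta^p]^\times=F^\times$, there is a fibration $X_n\to Y_n\to BF^\times$. By (Q4), the map

$$(\det,c_2,\dots,c_n)\colon Y_n\to BF^\times\times\mathcal E_2\times\dots\times\mathcal E_n$$

is a rational homology isomorphism on fibres over $BF^\times$, and hence on total spaces. It factors through $Y_\infty$. So in

$$H_d(GL_nF)\xrightarrow{\ \iota\ }H_d(Y_n)\longrightarrow H_d(Y_\infty)=H_d(GL_\infty F)$$

the second map is injective, and $\ker\iota$ is the kernel of stabilization to $GL_\infty F$.

Theorem C now gives the assertion for $d\ge n+2$. By (Q1), $\iota$ is bijective for $d\le n$ and injective for $d=n+1$.

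It remains to prove surjectivity for $d=n+1$. The class $c_{n+1}$ induces a map

$$H_{n+1}(Y_\infty)\to K_{n+1}^M(F)\otimes\mathbb Q.$$

By (Q4), it kills the image of $H_{n+1}(Y_n)$ and is injective on the Hurewicz image of $K_{n+1}^M(F)\otimes\mathbb Q$. The decomposition in (Q1) therefore shows that $H_{n+1}(Y_n)$ and $H_{n+1}(GL_nF)$ have the same image in $H_{n+1}(Y_\infty)$.

**(2)** If $F$ is algebraically closed, scalar multiplication

$$F^\times\times SL_n(F[\Delta^p])\to GL_n(F[\Delta^p])$$

is onto with finite central kernel. So the map $\iota$ for $GL_n$ is the map $\iota$ for $SL_n$ tensored with the identity of $H_*(F^\times)$. The assertions for $d\le n+2$ follow from (1).

If $\operatorname{kd}F\ge2$, then $\iota$ is not surjective in degree $2n$, by Theorem A. Suppose instead that $\operatorname{kd}F\le1$.

In positive characteristic, $SL_nF$ and $SL_\infty F$ are rationally acyclic. By (Q4), $H_*(X_n)$ injects into $H_*(X_\infty)=H_*(SL_\infty F)$. So $\iota$ is bijective.

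The field $\overline{\mathbb Q}$ is a directed union of totally imaginary number fields, and both sides commute with such unions. Let $E$ be one of these fields, with $r$ complex places. By (Q2), $\iota$ is injective over $E$, and its source has the Betti numbers of $SU(n)^r$.

By Borel's computation of the $K$-theory of $E$, for $i\ge2$ the group $H^j(E,\mathbb Q(i))$ has dimension $r$ when $j=1$ and vanishes otherwise. By (Q4), the target of $\iota$ is therefore the homology of $\prod_{i=2}^n(S^{2i-1})^r$. The Betti numbers agree and are finite, so $\iota$ is bijective. ∎
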